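# Almost polynomial linear programs for perfect graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1988 Yannakakis solved the clique versus independent set problem on any $n$-vertex graph with $O(\log^2 n)$ bits of communication. He deduced that the stable set polytope of a perfect graph has a linear extended formulation of size $n^{O(\log n)}$. Counterexamples to the Alon–Saks–Seymour conjecture have since shown that his protocol is optimal for general graphs. We show that $O(\log n\,(\log\log n)^2)$ bits suffice for perfect graphs. Hence perfect graphs have extended formulations and clique–stable set separators of size $n^{O((\log\log n)^2)}$.

The proof rests on a new structure theorem relating perfect graphs to partial orders. This theorem also shows that every perfect graph has two sets of size $\Omega(n/\log n)$ that are complete or anticomplete to each other, which is best possible.

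## 1. Introduction

In the *clique versus independent set problem* on a graph $G$, Alice holds a clique $Q$, Bob holds a stable set $S$, and they must decide whether $Q\cap S=\emptyset$. Let $\operatorname{cc}(G)$ be the deterministic communication complexity of this problem. Yannakakis [18] proved that $\operatorname{cc}(G)=O(\log^2 n)$ for every $n$-vertex graph.

Huang and Sudakov [12] disproved the Alon–Saks–Seymour conjecture and deduced the first nontrivial co-nondeterministic lower bound for the problem. They conjectured a separation that would make Yannakakis's bound tight. After work of Göös [9], Balodis et al. [1] and others, Pabbaraju [15] proved their conjecture. In particular, there are graphs with $\operatorname{cc}(G)=\Omega(\log^2 n)$.

These results leave open the case for which the problem was introduced, that of perfect graphs. Let $\operatorname{STAB}(G)$ be the convex hull of the incidence vectors of the stable sets of $G$. Its *extension complexity* $\operatorname{xc}(\operatorname{STAB}(G))$ is the least number of inequalities in a linear system whose solution set projects onto it. A *clique–stable set separator* is a family of vertex sets such that, whenever a clique $Q$ and a stable set $S$ are disjoint, some member contains $Q$ and misses $S$.

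For perfect graphs, Yannakakis's protocol bounds both the extension complexity and the separator size by $n^{O(\log n)}$. It has been open whether this is the right order; see Hu and Laurent [11]. Polynomial bounds are known for special classes [2, 11, 14, 18]. To my knowledge, no bound of the form $n^{o(\log n)}$ was known for either quantity for all perfect graphs.

**Theorem 1.** *Every perfect graph $G$ on $n\ge4$ vertices satisfies*
$$\operatorname{cc}(G)=O\big(\log n\,(\log\log n)^2\big).$$

This is optimal up to the factor $(\log\log n)^2$, since singleton inputs already require $\log n$ bits.

**Corollary 2.** *Every perfect graph $G$ on $n\ge 4$ vertices satisfies*
$$\operatorname{xc}(\operatorname{STAB}(G))\le n^{O((\log\log n)^2)},$$
*and has a clique–stable set separator of size $n^{O((\log\log n)^2)}$.*

We do not decide whether these two bounds can be made polynomial.

The main structural ingredient is the following notion. A *chart* in $G$ is a partially ordered set $U\subseteq V(G)$ of one of two designated kinds:

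- in a *clique chart*, any two adjacent vertices of $U$ are comparable;
- in a *stable chart*, any two nonadjacent vertices of $U$ are comparable.

For $u\in U$, the set $u^\uparrow=\{v\in U:v\ge u\}$ is a *cone* of the chart. Any linear order is a chart. We show that perfect graphs have charts that no single cone comes close to covering.

**Theorem 3.** *There is a constant $\delta\in(0,1)$ with the following property. Let $G$ be a perfect graph, and let $\mu$ be a probability measure on $V(G)$ with $\mu(v)<\delta$ for all $v$. Then $G$ has a nonempty chart $U$ such that*
$$\mu(U\setminus u^\uparrow)\ge\delta\qquad\text{for every }u\in U.$$

This is an analogue for perfect graphs of Fox and Pach's theorem that dense string graphs contain dense incomparability graphs [7].

Theorem 3 also settles a Ramsey-type problem. Two disjoint vertex sets are *complete* if all edges between them are present, and *anticomplete* if none is. In either case they form a *pure pair*. Fox [6] constructed, for all large $n$, comparability graphs with no pure pair whose sides both have size at least $15n/\log n$. He conjectured that every perfect graph has a pure pair with sides of size $n^{1-o(1)}$. Scott, Seymour and Spirkl [17] proved this conjecture. We obtain the exact order of magnitude.

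**Theorem 4.** *Every perfect graph on $n\ge2$ vertices has a pure pair with both sides of size $\Omega(n/\log n)$.*

Comparability graphs are perfect, so Fox's construction shows that this is sharp.

Sections 2 and 3 prove Theorems 3 and 4. Section 4 turns charts into a protocol, and Section 5 derives Corollary 2.

**Conventions.** Logarithms are to base 2. We write $N(v)$ for the neighbourhood of $v$, and $N[v]$ and $N[X]$ for closed neighbourhoods. The length of a path is its number of edges, and the path is even or odd accordingly. A *hole* is an induced cycle of length at least four. If $G$ is perfect, then neither $G$ nor its complement has an odd hole. This elementary fact is the only property of perfect graphs used in Sections 2–4.

## 2. Sparse graphs with no odd hole

Fix $\varepsilon=1/1000$. A graph $G$ with a probability measure $\mu$ on its vertices is *coherent* if $\mu(N[v])<\varepsilon$ for every $v$, and no two anticomplete sets both have measure at least $\varepsilon$. Reducing to this setting is standard in the study of pure pairs; see [4, 17].

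**Proposition 5.** *Suppose that $(G,\mu)$ is coherent and $G$ has no odd hole. Then $G$ has a clique chart $U$ with $\mu(U)\ge1/25$ in which every cone has measure less than $2\varepsilon$.*

We will use two consequences of coherence.

**(C1)** If $\mu(X)\ge\varepsilon$, then the vertices outside $X$ with no neighbour in $X$ have total measure less than $\varepsilon$.

**(C2)** If $\mu(X)\ge3\varepsilon$, then $G[X]$ has exactly one component of measure at least $\varepsilon$, called its *big component*. The other components have total measure less than $\varepsilon$.

For (C2), note that if a set of measure at least $3\varepsilon$ is partitioned into parts of measure less than $\varepsilon$, then the parts can be grouped into two sets, each of measure at least $\varepsilon$.

If $\mu(X)\ge5\varepsilon$ and $t\notin X$, let $K_X(t)$ be the vertex set of the big component of $G[X\setminus N(t)]$. The following facts are immediate.

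**(K1)** $\mu(X\setminus K_X(t))<2\varepsilon$.

**(K2)** A vertex of $X\setminus K_X(t)$ with a neighbour in $K_X(t)$ is adjacent to $t$.

**(K3)** If $t'\notin X$ has no neighbour in $K_X(t)$, then $K_X(t)\subseteq K_X(t')$.

We prove Proposition 5 in five steps. The aim is to find a family of sets $X\setminus K_X(t)$ that covers most of $X$ and whose traces on every edge are nested.

### Step 1. A path with a large neighbourhood

We begin with Gyárfás's path argument [10]. We build an induced path $q_1q_2\cdots$. Write $N_i=N[\{q_1,\dots,q_i\}]$ and $N_0=\emptyset$. When $\mu(N_i)<1/2$, let $G_i$ be the vertex set of the big component of $G-N_i$. Choose $q_1\in G_0$.

Suppose that $q_1\cdots q_i$ is an induced path, $G_{i-1}\cup\{q_i\}$ is connected, and $\mu(N_i)<1/2$. Then $G_i\subseteq G_{i-1}$, and $q_i$ is anticomplete to $G_i$. By connectivity, some $q_{i+1}\in G_{i-1}\setminus G_i$ has a neighbour in $G_i$. This vertex lies in $N_i\setminus N_{i-1}$ and differs from $q_i$. It therefore extends the induced path, and $G_i\cup\{q_{i+1}\}$ is connected.

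The process stops with a path $q_1\cdots q_m$ such that $1/2\le\mu(N_m)<1/2+\varepsilon$. Put
$$Y=V(G)\setminus N_m.$$
Then $\mu(Y)>1/2-\varepsilon$. The path is anticomplete to $Y$, so it has measure less than $\varepsilon$.

Let $h$ be least with $\mu(N_h)\ge1/4$. Let $T_0$ and $R_0$ be obtained from $N_h$ and $N_m\setminus N_h$, respectively, by removing the vertices of the path. Then
$$|\mu(T_0)-1/4|<\varepsilon,\qquad \mu(R_0)>1/4-2\varepsilon.$$

Call $(r,t)\in R_0\times T_0$ *bad* if $r$ is adjacent to $t$ or has no neighbour in $K_Y(t)$. For each $t$, the vertices $r$ with $(r,t)$ bad have measure less than $2\varepsilon$. By averaging, there is $r\in R_0$ for which the vertices $t$ with $(r,t)$ bad have measure less than $3\varepsilon$. Remove these from $T_0$ to obtain $T_1$. Then $\mu(T_1)>1/5$.

Let $\ell>h$ be least such that $r$ is adjacent to $q_\ell$. Rename the induced path $r\,q_\ell\,q_{\ell-1}\cdots q_1$ as
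$$P=p_0p_1\cdots p_\ell.$$
For $t\in T_1$, let $f(t)$ be the least index of a neighbour of $t$ on $P$. Split $T_1$ by the parity of $f$, and let $T$ be the heavier class. We have arranged that:

- $V(P)$, $T$ and $Y$ are disjoint, and $Y$ is anticomplete to $\{p_1,\dots,p_\ell\}$;
- $\mu(T)\ge1/10$, and the values of $f$ on $T$ are positive and have the same parity;
- $p_0$ has a neighbour in $K_Y(t)$ for every $t\in T$;
- every level set of $f$ has measure less than $\varepsilon$.

For subsets of $T$, write $W<W'$ if $f(w)<f(w')$ for all $w\in W$ and $w'\in W'$.

### Step 2. There are few caps

Call $t\in T$ an *$i$-cap* if $f(t)<i$ and the neighbours of $t$ among $p_0,\dots,p_i$ are exactly $p_{f(t)}$ and $p_{f(t)+1}$.

**Claim A.** *For every $i\le \ell$, the set of $i$-caps has measure less than $12\varepsilon$.*

*Proof.* We first show the following.

> (†) Let $x,s,s'$ be $i$-caps with distinct $f$-values, where $f(x)$ is the smallest or the largest of the three. If $x$ is adjacent to both $s$ and $s'$, then $s$ is adjacent to $s'$.

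Assume $f(s)<f(s')$. If $s$ and $s'$ were nonadjacent, then
$$x,\ s,\ p_{f(s)+1},\dots,p_{f(s')},\ s'$$
would be a hole of odd length $f(s')-f(s)+3$. This proves (†). We call $x$ the *centre* when applying it.

Suppose the claim fails. Since the level sets of $f$ are small, the $i$-caps can be partitioned as $W_1<W_2<W_3<W_4$, with measures at least $\varepsilon,\varepsilon,2\varepsilon,5\varepsilon$ respectively. Let $W_4'$ consist of the vertices of $W_4$ with neighbours in both $W_1$ and $W_2$. By (C1), $\mu(W_4')\ge3\varepsilon$.

We show that adjacent vertices $x\in W_3$ and $x'\in W_4'$ have the same neighbours in $W_2$. By (†) with centre $x'$, every neighbour of $x'$ in $W_1\cup W_2$ is adjacent to $x$. In particular, $x$ and $x'$ have a common neighbour $s_1\in W_1$. Conversely, let $s_2\in W_2$ be adjacent to $x$. By (†) with centre $x$, it is adjacent to $s_1$. By (†) with centre $s_1$, it is then adjacent to $x'$.

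Partition $W_4'$ according to neighbourhood in $W_2$. Each class has a common neighbour, so it has measure less than $\varepsilon$. Group the classes into two sets, each of measure at least $\varepsilon$. No vertex of $W_3$ has neighbours in both sets. Now (C1) gives $\mu(W_3)<2\varepsilon$, a contradiction. ∎

### Step 3. Three layers with controlled parity

Partition $T$ as $A_0<B_0<D_0$, where $\mu(A_0)$ and $\mu(B_0)$ lie in $[25\varepsilon,26\varepsilon)$. Then $\mu(D_0)>48\varepsilon$. Put $i_A=\min f(B_0)$ and $i_B=\min f(D_0)$.

Obtain $A$ from $A_0$ by removing the $i_A$-caps, and $B$ from $B_0$ by removing the $i_B$-caps. By Claim A,
$$\mu(A),\mu(B)>13\varepsilon.$$
Let $D$ consist of the vertices $y\in D_0$ such that
$$\mu\{s\in B: y\text{ has a neighbour in }K_Y(s)\}\ge\mu(B)/2. \tag{1}$$
For each $s\in B$, the vertices of $D_0$ with no neighbour in $K_Y(s)$ have measure less than $\varepsilon$. Averaging gives $\mu(D_0\setminus D)\le2\varepsilon$, so $\mu(D)>46\varepsilon$.

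**Claim B.** *Let $(s,t)$ belong to $A\times B$, $A\times D$ or $B\times D$, and suppose that $t$ has a neighbour in $K_Y(s)$. Then $s$ and $t$ are nonadjacent. Moreover, every induced path between them with interior in*
$$Y\cup\{x\in T:f(x)>f(t)\}$$
*is even.*

*Proof.* Both $t$ and $p_0$ have neighbours in the connected set $K_Y(s)$, and they are nonadjacent. Let $M$ be an induced path from $t$ to $p_0$ with interior in $K_Y(s)$, and let $d\ge2$ be its length. The path $p_0\cdots p_{f(t)}t$ forms a hole with $M$. Hence $f(t)+1+d$ is even.

If $s$ were adjacent to $t$, then $p_0\cdots p_{f(s)}\,s\,t$ would form a hole with $M$ of odd length $f(s)+2+d$. So $s$ and $t$ are nonadjacent.

Let $g\le f(t)$ be largest such that $s$ is adjacent to $p_g$. The removal of caps ensures that $g\ne f(s)+1$. If $g\ge f(s)+2$, then
$$p_0\cdots p_{f(s)}\,s\,p_g\cdots p_{f(t)}\,t$$
forms a hole with $M$ of length $(f(t)+1+d)+(f(s)+2-g)$. Thus $g\equiv f(s)\pmod2$. This congruence also holds in the remaining case $g=f(s)$.

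It follows that the induced path $s\,p_g\cdots p_{f(t)}\,t$ is even. Every path described in the claim forms a hole with this one, and so is even too. ∎

### Step 4. Comparing the sets $D$ and $Y$

**Claim C.** *Let $t,t'\in A$. Suppose that $t$ has a neighbour in $K_D(t')$ and $t'$ has a neighbour in $K_Y(t)$. Then $t$ and $t'$ are nonadjacent, and no induced path of length three between them has its interior in $D\cup Y$.*

*Proof.* Let $K$ be the big component of $Y\setminus(N(t)\cup N(t'))$. Then $K\subseteq K_Y(t)\cap K_Y(t')$.

The connected set $K_Y(t)$ contains a neighbour of $t'$, so it properly contains $K$. Choose $a\in K_Y(t)\setminus K$ with a neighbour in $K$. Necessarily $a$ is adjacent to $t'$. The set $K^+=K\cup\{a\}$ is connected and anticomplete to $t$.

Let $B'$ consist of the vertices of $B$ with a neighbour in $K$. By (C1), $\mu(B\setminus B')<\varepsilon$. By Claim B, the set $B'$ is anticomplete to $\{t,t'\}$.

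Choose a shortest path $R=t\,y_1\cdots y_b$ such that all $y_i$ lie in $K_D(t')$ and $y_b$ has a neighbour in $K^+\cup B'$. Such a path exists because $K_D(t')$ is connected, contains a neighbour of $t$, and has an edge to $K$ by coherence. The path $R$ is induced. Its end $y=y_b$ is its only vertex with a neighbour in $K^+\cup B'$.

We next define an even path $R'$.

*Case 1: $y$ has no neighbour in $K^+$.* Then $y$ has a neighbour $s\in B'$. Let $R'$ be $R$ followed by $s$. This path is induced and has interior in $D$. It is even by Claim B for $(t,s)$.

*Case 2: $y$ has a neighbour in $K^+$.* By (1), there is $s\in B'$ such that $y$ has a neighbour in $K_Y(s)$. By Claim B, $s$ and $y$ are nonadjacent. Take an induced path $M$ from $y$ to $s$ with interior in $K^+$. It is even by Claim B for $(s,y)$. The concatenation of $R$ and $M$ is induced and has interior in $D\cup Y$, so it is even by Claim B for $(t,s)$. Hence $R$ is even. Put $R'=R$.

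In both cases $R'$ is an induced path of positive even length starting at $t$. Its other vertices lie in $B\cup D$ and are nonadjacent to $t'$. Its last vertex $x$ is its only vertex with a neighbour in $K^+$.

There is an even induced path from $x$ to $t'$ with interior in $K^+$. If $x$ is adjacent to $a$, take $x\,a\,t'$. Otherwise $x$ has a neighbour in $K\subseteq K_Y(t')$, and every such induced path is even by Claim B for $(t',x)$.

Append this path to $R'$. We obtain an even path $F$ from $t$ to $t'$, of length at least four, with interior in $B\cup D\cup Y$. Its only possible chord is $tt'$. That edge would create an odd hole, so $t$ and $t'$ are nonadjacent.

Finally, let $F'$ be an induced path from $t$ to $t'$ with interior in $\{p_1,\dots,p_i\}$, where $i=\max(f(t),f(t'))$. Its interior is anticomplete to $B\cup D\cup Y$. Thus $F\cup F'$ is a hole, and $F'$ is even. An induced path of length three as in the claim would form an odd hole with $F'$. ∎

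### Step 5. The chart

For $X\in\{D,Y\}$, say that $t,t'\in A$ *cross in $X$* if there is an edge $yy'$ with
$$y\in K_X(t')\setminus K_X(t),\qquad y'\in K_X(t)\setminus K_X(t').$$

Suppose they cross in $X$, and let $X'$ be the other member of $\{D,Y\}$. By (K2), $t\,y\,y'\,t'$ is a path whose only possible chord is $tt'$. So the conclusion of Claim C fails for both $(t,t')$ and $(t',t)$.

Now $t$ has a neighbour in $K_X(t')$, and $t'$ has one in $K_X(t)$. Claim C therefore implies that $t$ has no neighbour in $K_{X'}(t')$, and that $t'$ has none in $K_{X'}(t)$. By (K3),
$$t,t'\text{ cross in }X\quad\Longrightarrow\quad K_{X'}(t)=K_{X'}(t'). \tag{2}$$

Let $Z\subseteq A$ be maximal such that no two of its members cross in either $D$ or $Y$. By (2), for every $t\in A$ there are $z\in Z$ and $X\in\{D,Y\}$ with $K_X(t)=K_X(z)$. Fix one choice of $X$ that works for all $t$ in a set $A'\subseteq A$ with $\mu(A')\ge\mu(A)/2$.

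For $y\in X$ define
$$\sigma(y)=\{z\in Z:y\notin K_X(z)\},$$
and put $U=\{y\in X:\sigma(y)\neq\emptyset\}$. Every vertex of $X$ with a neighbour in $A'$ belongs to $U$. By (C1), $\mu(U)>45\varepsilon>1/25$.

Order $U$ by strict inclusion of the sets $\sigma(y)$, and order vertices with equal $\sigma$ by a fixed enumeration. If $y$ and $y'$ are adjacent, then $\sigma(y)$ and $\sigma(y')$ are nested, since otherwise two members of $Z$ would cross in $X$. So $U$ is a clique chart.

For any $z\in\sigma(y)$ we have $y^\uparrow\subseteq X\setminus K_X(z)$. By (K1), every cone has measure less than $2\varepsilon$. This proves Proposition 5. ∎

## 3. Charts and pure pairs in perfect graphs

We use Rödl's theorem [16] in its maximum-degree form, as stated in [17, Section 2].

> For every graph $H$ and every $\eta>0$ there is $\rho\in(0,1]$ such that every graph $G$ with no induced copy of $H$ has a set $X$ of at least $\rho|V(G)|$ vertices for which $G[X]$ or its complement has maximum degree less than $\eta|X|$.

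**Proof of Theorem 3.** Take $\rho$ for $H=C_5$ and $\eta=\varepsilon/2$. Put $\delta=\rho\varepsilon/4$.

Choose an integer $N\ge2|V(G)|$, and replace each vertex $v$ by $\lfloor N\mu(v)\rfloor$ pairwise nonadjacent copies. The resulting graph has at least $N/2$ vertices. It has no induced $C_5$, because $G$ has none and no two vertices of $C_5$ have the same neighbourhood.

Let $X$ be given by Rödl's theorem, and let $\nu(v)$ be the fraction of $X$ consisting of copies of $v$. Then
$$\nu(v)\le2\mu(v)/\rho<\varepsilon/2.$$
Let $G'$ be the subgraph induced on the support of $\nu$ by $G$ or by its complement, according to the outcome of Rödl's theorem. Then $G'$ has no odd hole, and $\nu(N_{G'}[v])<\varepsilon$ for all its vertices.

If $G'$ has two anticomplete sets of $\nu$-measure at least $\varepsilon$, order each of them linearly, with no comparabilities between them. Otherwise $(G',\nu)$ is coherent, and we apply Proposition 5.

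In either case $G'$ has a nonempty clique chart $U$ with $\nu(U\setminus u^\uparrow)\ge\varepsilon$ for all $u\in U$. This is a chart in $G$, and $\mu(U\setminus u^\uparrow)\ge\rho\varepsilon/2\ge\delta$. ∎

The step from Theorem 3 to Theorem 4 is essentially a known fact about posets, due to Fox, Pach and Tóth [8]. We include a proof.

**Proof of Theorem 4.** Any two vertices form a pure pair, so we may assume that $n$ is large. Theorem 3 with the uniform measure gives a nonempty chart $U$ with $|U\setminus u^\uparrow|\ge\delta n$ for all $u\in U$. Put
$$L=\lceil\log n\rceil+1,\qquad m=\lfloor\delta n/(7L)\rfloor\ge1.$$
Two subsets of $U$ with no comparabilities between them form a pure pair. Suppose there are no two such subsets of size $m$.

Divide the first $6mL$ elements of a linear extension of $U$ into consecutive blocks $B_1,\dots,B_L$ of size $6m$. We define sets $B_i'\subseteq B_i$ of size at least $5m$, starting with $B_L'=B_L$.

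Suppose $B_{i+1}'$ is defined. For $X\subseteq B_i$, let $\Gamma(X)$ be the set of elements of $B_{i+1}'$ above some element of $X$. Choose a largest $X_i\subseteq B_i$ with
$$|X_i|\le2m,\qquad |\Gamma(X_i)|\le2|X_i|.$$
At least $m$ elements of $B_{i+1}'$ are incomparable with every element of $X_i$, so $|X_i|<m$. Put $B_i'=B_i\setminus X_i$. By the choice of $X_i$, every nonempty $X\subseteq B_i'$ with $|X|\le m$ satisfies $|\Gamma(X)|>2|X|$.

Iterating this expansion shows that any $u\in B_1'$ lies below at least $m$ elements of $B_L$. All but fewer than $m$ of the elements after $B_L$ are comparable with one of these, and hence lie above $u$. Therefore
$$|U\setminus u^\uparrow|<6mL+m\le\delta n,$$
a contradiction. ∎

## 4. From charts to a protocol

Alice's clique meets a clique chart in a chain, which lies in a single cone. Naming that cone discards a constant fraction of the vertices, but may cost $\log n$ bits. Repeating this would only recover Yannakakis's bound.

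Instead we name only cones from a short list of heavy ones. We halve the weights of the chart's uncovered vertices and keep their chart for later, as in the multiplicative weights method. Stored charts are merged in batches of size $2,4,8,\dots$. The next lemma lets a player describe an approximate position in all the charts of a batch at once.

### 4.1. A selection lemma

This is a form of the approximately stable committee theorem of Jiang, Munagala and Wang [13]. The proof follows their iterated rounding of the stable lotteries of [3].

**Lemma 6.** *Suppose each of $T$ voters has a total preorder on a finite nonempty set of candidates, and let $0<\theta\le1$. There is a set $W$ of at most $24/\theta$ candidates such that, for every candidate $c$, at most $\theta T$ voters strictly prefer $c$ to every member of $W$.*

*Proof.* Write $c\succ_tW$ if voter $t$ strictly prefers $c$ to every member of $W$. Fix a nonempty set $I$ of voters and an integer $s\ge0$.

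If $c,c_1,\dots,c_s$ are independent samples from any one distribution on candidates, symmetry gives
$$\Pr[c\succ_t\{c_1,\dots,c_s\}]\le1/(s+1).$$
By the minimax theorem, there is a random set $W$ of at most $s$ candidates such that
$$\sum_{t\in I}\Pr[c\succ_tW]\le |I|/(s+1)\qquad\text{for every }c.$$

Call $c$ *high for $t$* if $\Pr[c\succ_tW]>1/2$. Each candidate is high for at most $2|I|/(s+1)$ voters in $I$. Say that an outcome $W$ *satisfies* $t$ if every $c$ with $c\succ_tW$ is high for $t$. If $W$ does not satisfy $t$, then a fixed most preferred non-high candidate $c_t$ has $c_t\succ_tW$. This has probability at most $1/2$.

So some outcome $W$ satisfies at least half of $I$. For every $c$, at most $2|I|/(s+1)$ of the satisfied voters have $c\succ_tW$.

Apply this in rounds $i=0,1,\dots$, using $s_i=\lfloor(8/\theta)(2/3)^i\rfloor$ and removing the satisfied voters each time. At most $2^{-i}T$ voters enter round $i$. The union of the chosen sets has size at most $24/\theta$. The number of voters who strictly prefer a given candidate to all its members is at most
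$$\sum_{i\ge0}\frac{2\cdot2^{-i}T}{s_i+1}\le\frac{\theta T}{4}\sum_{i\ge0}(3/4)^i=\theta T.\qquad∎$$

### 4.2. Atlases and labels

Fix a perfect graph $G$ on $n\ge4$ vertices, Alice's clique $Q$, and Bob's stable set $S$.

An *atlas of length $T$ on $X\subseteq V(G)$* is a sequence of charts $U_1,\dots,U_T\subseteq X$. Empty charts are allowed. Alice *owns* the clique charts and Bob owns the stable charts. Let $c(v)$ be the number of charts containing $v$.

An *$m$-label* of a player is a sequence $F=(F_1,\dots,F_T)$. If the player owns $U_t$, then $F_t$ is a union of at most $m$ cones of $U_t$. Otherwise $F_t=\emptyset$. For $\eta\ge0$, put
$$[F]_\eta=\{v:\ v\in F_t\text{ for more than }\eta T\text{ indices }t\}.$$

An atlas can be restricted to a subset $X'$. Every $m$-label of the restricted atlas has the form $(F_t\cap X')_t$ for some $m$-label $F$ of the original atlas.

With $\delta$ from Theorem 3, define the constants
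$$\alpha=\sqrt{1-\delta/2}\in(1/2,1),\qquad \gamma=\log(1/\alpha)\in(0,1).$$
Let $J$ be the least integer with $2^J\ge(2/\gamma)\log n$. Put $\theta=\gamma/(4J)$ and $k=\lceil24/\theta\rceil$. Thus $2^J=O(\log n)$, and both $J$ and $k$ are $O(\log\log n)$. For $0\le j\le J$ put
$$m_j=k^{J-j},\qquad \lambda_j=\alpha^{2^j+1},\qquad \beta_j=(1-\alpha)\,2^{-6\cdot2^j}.$$

An object is *public* if it is determined by the graph and the messages sent so far. All choices not assigned to a player are made by a fixed rule from public information.

**Lemma 7.** *For each $0\le j\le J$ there is a protocol $\Pi_j$ with the following property. Its input is a public set $X\subseteq V(G)$ with public positive weights $w$ satisfying $w(X)\le1$. It either finds a vertex of $Q\cap S$, or produces a public set $X'\subseteq X$ and a public atlas of length $2^j$ on $X'$ such that:*

**(a)** $Q\cap S\cap X\subseteq X'$;

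**(b)** $\sum_{v\in X'}w(v)2^{-c(v)}\le\lambda_j$;

**(c)** $w([F]_{j\theta})\le\beta_j$ *for every $m_j$-label $F$ of either player.*

*The worst-case costs $C_j$ satisfy $C_0=O(J\log k)$ and $C_{j+1}\le2C_j+O(k2^j)$.*

*Proof.* We use induction on $j$. The players stop whenever they find a vertex of $Q\cap S$.

**The case $j=0$.** Here $\lambda_0=1-\delta/2$. If $X$ is empty, return it with an empty chart. If some vertex $v$ has $w(v)\ge\delta w(X)$, each player says whether they hold $v$. Unless both do, return $X\setminus\{v\}$ with an empty chart. Conditions (a)–(c) hold in both cases.

Otherwise, Theorem 3 applied to $G[X]$ gives a nonempty chart $U\subseteq X$ with
$$w(U\setminus u^\uparrow)\ge\delta w(X)\qquad\text{for all }u\in U.$$
Build a list of cones greedily. As long as some cone has weight greater than $\beta_0/m_0$ outside the union of the listed cones, append it. The list has at most $m_0/\beta_0$ members. Let $Z$ be their union.

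If the list is empty, put $L=\emptyset$. Otherwise the owner of $U$ names a listed cone $L$ containing the part of their input that lies in $Z$. Such a cone exists: that part is a chain, and if it is nonempty, any listed cone containing its least element will do. The cost is $O(\log(m_0/\beta_0))=O(J\log k)$.

Return $X'=X\setminus(Z\setminus L)$ with the chart $U\setminus Z$. Condition (a) holds because the owner holds no deleted vertex. Every vertex of $U\setminus L$ is either deleted or lies in the returned chart. These vertices have weight at least $\delta w(X)$, which gives (b). Every cone of the returned chart has weight at most $\beta_0/m_0$, which gives (c).

**From $j$ to $j+1$.** Write $T=2^j$.

*Two recursive calls.* Run $\Pi_j$ on $(X,w)$, obtaining a set $X_1$ and an atlas with counting function $c_1$. On $X_1$ define
$$w_1(v)=w(v)2^{-c_1(v)}/\lambda_j.$$
By (b), $w_1(X_1)\le1$. Also $w\le2^Tw_1$ on $X_1$. Run $\Pi_j$ on $(X_1,w_1)$, obtaining a set $X_2$ and an atlas with counting function $c_2$.

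Restrict the first atlas to $X_2$ and append the second. This gives an atlas $\mathcal A$ of length $2T$ on $X_2$, with
$$\sum_{v\in X_2}w(v)2^{-c_1(v)-c_2(v)}\le\lambda_j^2. \tag{3}$$
A vertex lying in more than $2j\theta T$ entries of a label lies in more than $j\theta T$ entries of one of its two halves. Applying (c) to both calls gives
$$w([F]_{j\theta})\le(1+2^T)\beta_j\quad\text{for every $m_j$-label $F$ of $\mathcal A$}. \tag{4}$$

*Alice's message.* Build a public list $F^1,\dots,F^r$ of Alice's $m_{j+1}$-labels of $\mathcal A$ greedily. Append a label $F$ whenever $[F]_{(j+1)\theta}$ has weight greater than $\beta_{j+1}$ outside the corresponding sets of the labels already listed. Stop when there is no such label. Then $r\le1/\beta_{j+1}$. Put
$$Z_A=\bigcup_{i=1}^r[F^i]_{(j+1)\theta}.$$

If $r=0$, put $L_A=\emptyset$. Otherwise Alice proceeds as follows. For each index $t$, the sets $F^i_t\cap Q$ are nested as $i$ varies. Indeed, if Alice owns the $t$-th chart $U_t$, they are final segments of the chain $Q\cap U_t$. If she does not, they are empty.

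Regard the $2T$ indices as voters and the listed labels as candidates. Voter $t$ ranks the labels by inclusion of the sets $F^i_t\cap Q$. Alice sends a set $W\subseteq\{1,\dots,r\}$ of size at most $k$ given by Lemma 6. This costs $O(k\log(r+1))=O(k2^j)$ bits.

Define
$$F^*_t=\bigcup_{i\in W}F^i_t,\qquad L_A=[F^*]_{j\theta}.$$
Since $km_{j+1}=m_j$, the sequence $F^*$ is an $m_j$-label. By (4),
$$w(L_A)\le(1+2^T)\beta_j. \tag{5}$$

For each $i$, the choice of $W$ ensures that $F^i_t\cap Q\subseteq F^*_t$ for all but at most $2\theta T$ indices $t$. A vertex of $Q\cap Z_A$ lies in more than $2(j+1)\theta T$ entries of some $F^i$. It therefore lies in more than $2j\theta T$ entries of $F^*$. Thus
$$Q\cap Z_A\subseteq L_A. \tag{6}$$

*Bob's message.* Bob does the same with his labels of $\mathcal A$. This gives public sets $Z_B$ and $L_B$ with $S\cap Z_B\subseteq L_B$ and $w(L_B)\le(1+2^T)\beta_j$.

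*The output.* Return
$$X'=X_2\setminus\big((Z_A\setminus L_A)\cup(Z_B\setminus L_B)\big),$$
together with the restriction of $\mathcal A$ to $X_2\setminus(Z_A\cup Z_B)\subseteq X'$.

Condition (a) follows from the two recursive calls, from (6), and from its analogue for Bob. Condition (c) follows from the stopping rule for the two lists.

For (b), the vertices outside $Z_A\cup Z_B$ keep their counts, so they contribute at most $\lambda_j^2$ by (3). Every other vertex of $X'$ lies in $L_A\cup L_B$. By (5) and its analogue, these vertices contribute at most
$$2(1+2^T)\beta_j\le(1-\alpha)2^{2-5T}\le(1-\alpha)2^{-2T-1}\le(1-\alpha)\alpha^{2T+1}=\lambda_{j+1}-\lambda_j^2.$$
This proves (b). Apart from the two recursive calls, the players sent $O(k2^j)$ bits. ∎

### 4.3. Proof of Theorem 1

Run $\Pi_J$ with $X=V(G)$ and $w\equiv1/n$. The cost recurrence gives
$$C_J=O\big(2^J(J\log k+Jk)\big)=O\big(\log n\,(\log\log n)^2\big).$$
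Suppose the protocol does not find a vertex of $Q\cap S$. We show that $X'=\emptyset$. By (a), the players can then conclude that $Q\cap S=\emptyset$.

Write $T=2^J$, and suppose that $v\in X'$. By (b), $2^{-c(v)}/n\le2^{-\gamma(T+1)}$. Hence
$$c(v)\ge\gamma(T+1)-\log n>\gamma T/2.$$
So one player owns more than $\gamma T/4=J\theta T$ charts containing $v$. Take the cone of $v$ in each of these charts, and the empty set in all other positions. This is a $1$-label $F$ with $v\in[F]_{J\theta}$. Since $m_J=1$, condition (c) gives
$$1/n\le\beta_J<2^{-6T}\le n^{-12},$$
a contradiction. ∎

## 5. Consequences

**Proof of Corollary 2.** We follow Yannakakis [18]. The protocol partitions the disjoint pairs $(Q,S)$ into $r\le2^{\operatorname{cc}(G)}$ nonempty rectangles $\mathcal Q_i\times\mathcal S_i$. The $r$ sets $\bigcup_{Q\in\mathcal Q_i}Q$ form a clique–stable set separator.

For a perfect graph, Chvátal's theorem [5] states that
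$$\operatorname{STAB}(G)=\Big\{x\ge0:\ \sum_{v\in Q}x_v\le1\text{ for every clique }Q\Big\}.$$
Consider the following system in $x\in\mathbb R^{V(G)}$ and $y\in\mathbb R^r$:
$$x\ge0,\qquad y\ge0,\qquad \sum_{v\in Q}x_v+\sum_{i:\,Q\in\mathcal Q_i}y_i=1\quad\text{for every clique }Q.$$
Every solution has $x\in\operatorname{STAB}(G)$. Conversely, the incidence vector of a stable set $S$ extends to a solution: put $y_i=1$ if $S\in\mathcal S_i$, and $y_i=0$ otherwise. So the system projects onto $\operatorname{STAB}(G)$.

The system has $n+r$ inequalities, and at most $n+r$ of its equations are linearly independent. By Theorem 1, $r\le n^{O((\log\log n)^2)}$. ∎

The corollary bounds the size of the linear program. We make no claim about the time needed to construct it.

**The Alon–Saks–Seymour problem.** Suppose the edges of a graph $H$ are partitioned into bicliques with sides $(A_i,B_i)$, for $1\le i\le m$. Let $\Gamma$ be any graph on $\{1,\dots,m\}$ in which distinct $i,j$ are adjacent whenever $B_i\cap B_j\ne\emptyset$, and nonadjacent whenever $A_i\cap A_j\ne\emptyset$. The reduction of Alon and Haviv, described in [12, Section 4], gives $\chi(H)\le2^{\operatorname{cc}(\Gamma)}$.

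If $\Gamma$ can be chosen perfect, Theorem 1 therefore gives $\chi(H)\le m^{O((\log\log m)^2)}$. So the counterexamples of [1, 9, 15], once large enough, admit no perfect choice of $\Gamma$.
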